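\documentclass[11pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pk}{\operatorname{pack}}

\begin{document}

\title{\bf Disc packings and the asymptotic Hofer norm:\\ the case of rational ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work computes the asymptotic Hofer norm on the fundamental group of the Hamiltonian group of every rational ruled symplectic surface. For the monotone one-point blow-up of $\CP^2$, with lines of area one, the generator has asymptotic norm $1/36$. This answers a question of Polterovich. We also determine both one-sided asymptotic norms for blow-ups of every size, which answers a question of McDuff.

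The second result concerns the monotone blow-ups of $\CP^2$ at two and three points, where we compute the asymptotic norm of all toric loops. In every case the lower bound given by Floer theory is sharp. The matching upper bounds come from a criterion that reduces the problem to packing discs in reduced surfaces.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $(M,\omega)$ be a closed symplectic manifold. The Hofer norm $\|\gamma\|$ of a class $\gamma\in\pi_1(\Ham(M,\omega))$ is the infimum of the Hofer lengths of the loops that represent it. Polterovich \cite{P2} studied its asymptotic version
\[
\|\gamma\|_\infty=\lim_{k\to\infty}\frac{\|\gamma^k\|}{k},
\]
and showed that it obstructs the existence of strictly ergodic loops in the class $\gamma$. It is positive for every nontrivial class on the monotone one-point blow-up of $\CP^2$, see \cite{P1,P2}.

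Polterovich raised in \cite{P2} the problem of finding the exact value of $\|\gamma\|_\infty$ in this example, or in any example where it is positive. The difficulty is that a loop which minimizes length in its class stops doing so after enough iterations. McDuff \cite[Section 5]{Mc1} asked for the one-sided analogues $\ell^\pm_\infty(\gamma)$ on the one-point blow-ups of all sizes.

Lower bounds for these quantities come from the Seidel representation and from spectral invariants. For rational ruled surfaces these invariants have been computed by Polterovich \cite{P1}, McDuff \cite{Mc1}, Ostrover \cite{Os} and Humili\`ere--Jannaud--Leclercq \cite{HJL}. As far as we know, no positive lower bound for $\|\gamma\|_\infty$ had been shown to be sharp. In this work we prove the matching upper bounds and so answer both questions.

\subsection{The asymptotic Hofer norm of rational ruled surfaces}
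For $0<\delta<1$, let $M_\delta$ be the one-point blow-up of $\CP^2$ in which a line has area $1$ and the exceptional curve has area $\delta$. It is the toric surface with moment polygon
\[
\{x\geq0,\ y\geq0,\ \delta\leq x+y\leq1\}.
\]
The group $\pi_1(\Ham(M_\delta))$ is infinite cyclic. It is generated by the class $\alpha$ of the circle action with Hamiltonian $x$, see \cite{AM,Mc1}.

\begin{thm}[Section \ref{sec:large} and Section \ref{sec:small}]\label{thm:blowup}
We have $\ell^+_\infty(\alpha)=0$ and
\[
\|\alpha\|_\infty=\ell^-_\infty(\alpha)=
\begin{cases}
\dfrac{1-2\delta-2\delta^2}{3(1+\delta)}&\text{ if }0<\delta\leq 1/3,\\[3mm]
\dfrac{(1-\delta)^2}{12(1+\delta)}&\text{ if }1/3\leq\delta<1.
\end{cases}
\]
In particular, $\|\alpha\|_\infty=1/36$ in the monotone case $\delta=1/3$.
\end{thm}
For comparison, the circle action itself has length $1$.

Up to scaling, the other rational ruled surfaces are the products $S^2\times S^2$ whose factors have areas $\lambda\geq1$ and $1$. Here $\pi_1(\Ham)$ is finite if $\lambda=1$, and has rank one if $\lambda>1$, see \cite{AM}. For $\lambda>1$ the manifold is symplectomorphic to the second Hirzebruch surface, with moment polygon
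\begin{equation}\label{eqn:F2}
\{0\leq y\leq1,\ |x|\leq y+(\lambda-1)/2\}.
\end{equation}
Let $\beta$ be the class of the circle action with Hamiltonian $y$ on this surface.

\begin{thm}[Section \ref{sec:product}]\label{thm:product}
For $\lambda>1$ we have $\ell^+_\infty(\beta)=0$ and $\|\beta\|_\infty=\ell^-_\infty(\beta)=\dfrac1{6\lambda}$.
\end{thm}
By homogeneity, the two theorems determine the asymptotic norms of all classes on all rational ruled surfaces. The method also applies to the remaining monotone toric blow-ups.

\begin{thm}[Section \ref{sec:monotone}]\label{thm:monotone}
Let $M$ be the monotone blow-up of $\CP^2$ at two or three points. Place its moment polygon so that the origin has affine distance $1$ from every edge, and let $b$ be the barycenter. The loop $\gamma$ generated by an integral linear function $f$ satisfies $\|\gamma\|_\infty=|f(b)|$.
\end{thm}
For three points one has $b=0$ and $\Ham(M)\simeq T^2$, see \cite{Ev}. Thus the asymptotic norm vanishes identically on a fundamental group isomorphic to $\Z^2$.

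\subsection{Invariant measures and packings}
Functions on the moment polygon $\Delta$ generate commuting flows. The asymptotic Hofer norm therefore defines a seminorm on $C(\Delta)$, and we estimate it by duality.

Conjugation changes a flow by a bounded amount in Hofer's metric. This is the principle behind Sikorav's trick, see \cite[Chapter 8]{P3}, and Polterovich--Shelukhin \cite{PS} used it to relate Hofer's geometry to packing problems. We apply it to two kinds of diffeomorphisms.
\begin{enumerate}
\item The first kind reverses segments in $\Delta$. These segments are the symmetric probes of Abreu--Borman--McDuff \cite{ABM} and Brendel \cite{Br}. Their dynamics on a rectangle was studied by Brendel--Kim \cite{BK}. They force a measure dual to the seminorm to be evenly spread along polygons parallel to $\partial\Delta$.
\item The second kind moves discs in reduced surfaces to disjoint positions. It imposes bin packing inequalities on the dual measure.
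\end{enumerate}
Theorem \ref{thm:criterion} combines these two constraints into an upper bound. To make the bound sharp we have to use all the volume of $M$. We also have to use the hypersurfaces that lie over the bisectors of the corners of $\Delta$, although they have no volume. This is done in Lemma \ref{lem:corner} and Proposition \ref{prop:capacity}.

\subsection{Future directions}
Two questions remain open here. The first is to compute the asymptotic norm of toric loops on other toric manifolds. The proof of Theorem \ref{thm:criterion} works in every dimension, but a general polytope has few symmetric probes. The second is to determine the growth of $\|\alpha^k\|-k\|\alpha\|_\infty$, about which our duality argument says only that it is $o(k)$.

\subsection{Outline of the paper}
In Section \ref{sec:prelim}, we review Hofer's norm, toric surfaces and the facts that we need from Floer theory. In Section \ref{sec:packings}, we prove the packing criterion and construct packings along families of probes. In Section \ref{sec:measures}, we describe the invariant measures of the polygons under consideration and bound their packing numbers from below. In Section \ref{sec:proofs}, we prove the three theorems.

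\section{An introduction to Hofer's norm and toric surfaces}\label{sec:prelim}
\subsection{Hofer's norm}
Let $\tHam$ be the universal cover of $\Ham(M,\omega)$. It contains $\pi_1(\Ham)$ as a central subgroup. A Hamiltonian $H_t$, $t\in[0,1]$, generates an element $\phi_H\in\tHam$. For a function $F$ on $M$, we write $\langle F\rangle$ for its mean value and put $\osc F=\max F-\min F$.

\begin{dfn}
For $g\in\tHam$, define
\[
\|g\|=\inf\int_0^1\osc H_t\,dt,\qquad
\ell^+(g)=\inf\int_0^1\big(\max H_t-\langle H_t\rangle\big)\,dt,\qquad \ell^-(g)=\ell^+(g^{-1}),
\]
where the infima run over all $H$ with $\phi_H=g$. These functions are subadditive and invariant under conjugation. We put $\|g\|_\infty=\lim\|g^k\|/k$ and $\ell^\pm_\infty(g)=\lim\ell^\pm(g^k)/k$.
\end{dfn}
The definition gives
\begin{equation}\label{eqn:sum}
\ell^\pm_\infty(g)\geq0,\qquad \ell^+_\infty(g)+\ell^-_\infty(g)\leq\|g\|_\infty .
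\end{equation}
The pseudometric $\|g^{-1}h\|$ is bi-invariant, and for all $g,\psi\in\tHam$ we have
\begin{equation}\label{eqn:conj}
\|g^{-1}\psi g\psi^{-1}\|\leq2\|\psi\|.
\end{equation}

\subsection{Toric surfaces and reflections}
From now on, $M$ is a closed toric symplectic four-manifold with moment map $\mu:M\to\Delta\subset\R^2$. Integral affine functions on $\Delta$ generate circle actions of period one. The map $\mu$ sends the symplectic volume to the Lebesgue measure. The part of $M$ over a relatively open convex subset of $\Delta$ is determined by that subset, see \cite{KL}.

For $f\in C^\infty(\Delta)$, write $\phi_f$ for $\phi_{f\circ\mu}$ and define
\[
[f]=\|\phi_f\|_\infty .
\]
Since $\phi_{f+g}=\phi_f\phi_g$, this is a seminorm. It satisfies $[f]\leq\osc f$, so it vanishes on constants and extends continuously to $C(\Delta)$.

\begin{lem}\label{lem:sikorav}
Let $u_1,\ldots,u_n\in C^\infty(\Delta)$ and $\psi_1,\ldots,\psi_n\in\Ham$. If the functions $v_i=u_i\circ\mu\circ\psi_i^{-1}$ Poisson commute, then $[\sum u_i]\leq\osc(\sum v_i)$.
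\end{lem}
\begin{proof}
The element $\phi_{kv_i}$ is the conjugate of $\phi_{ku_i}$ by a lift of $\psi_i$. By \eqref{eqn:conj} and bi-invariance, the distance between $\prod_i\phi_{ku_i}=\phi_{k\sum u_i}$ and $\prod_i\phi_{kv_i}=\phi_{k\sum v_i}$ is bounded independently of $k$.
\end{proof}

\begin{dfn}\label{dfn:reflection}
Let $(w,\rho)$ be integral affine coordinates on $\R^2$, and let $I$ be an open interval. Suppose that $U=\Delta\cap\{w\in I\}$ consists of the segments $0\leq\rho\leq l(w)$, $w\in I\cap w(\Delta)$, where $l$ is affine with integer slope. The involution
\[
R:U\to U,\qquad R(w,\rho)=(w,\,l(w)-\rho)
\]
is called a \textit{reflection} of $\Delta$ with domain $U$.
\end{dfn}
The next lemma is a version of Brendel's theorem on symmetric probes \cite{Br}.

\begin{lem}\label{lem:reflection}
For every compact set $K\subset U$ there is $\psi\in\Ham$ that preserves $w\circ\mu$ and satisfies $\mu\circ\psi=R\circ\mu$ near $\mu^{-1}(K)$. Consequently $[u-u\circ R]=0$ for every smooth function $u$ with compact support in $U$.
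\end{lem}
\begin{proof}
Let $w$ be the fiber coordinate of $T^*S^1$. Reduce $T^*S^1\times\C^2$ along the hypersurface $\pi|z_1|^2+\pi|z_2|^2=l(w)$, and put $\rho=\pi|z_1|^2$. The set $\mu^{-1}(U)$ is obtained by restricting $w$ and making a symplectic cut at each edge $\{w=\mathrm{const}\}$ contained in $U$. The group $SU(2)$ acts on it in a Hamiltonian way and preserves $w$. The element $(z_1,z_2)\mapsto(z_2,-z_1)$ covers $R$.

Let $H$ generate a one-parameter subgroup whose time-one map is this element. Choose $\chi\in C_c^\infty(I)$ equal to $1$ near $w(K)$, and let $\psi$ be the time-one map of $\chi(w)H$. This proves the first claim.

If $K$ contains the support of $u$, then $u\circ\mu\circ\psi=u\circ R\circ\mu$ on $M$. The second claim now follows from Lemma \ref{lem:sikorav}.
\end{proof}

\subsection{Spectral invariants}
Let $c:\tHam\to\R$ be the spectral invariant of the unit of quantum cohomology. We choose the sign convention for which $c\leq\ell^+$. The function $c$ is subadditive and Lipschitz for Hofer's pseudometric. Put $\bar c(g)=\lim c(g^k)/k$, and for $f\in C^\infty(\Delta)$ put
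\[
\zeta(f)=\langle f\rangle+\bar c(\phi_f).
\]
This is the partial quasi-state of Entov and Polterovich. We quote two known facts about it.

\begin{thm}[\cite{EP1,EP2,FOOO1,FOOO2}]\label{thm:floer}
\leavevmode
\begin{enumerate}
\item If $f$ vanishes at every point of $\Delta$ whose fiber is not displaceable, then $\zeta(f)=0$.
\item Let $\Delta=\{\xi\mid v_i\cdot\xi+\lambda_i\geq0\}$, where the $v_i$ are the primitive inward normals, and suppose that the toric surface is Fano. If the potential $\sum_iT^{\lambda_i}z^{v_i}$ has a critical point over the Novikov field with valuation $q\in\operatorname{Int}\Delta$, then $\zeta(f)\geq f(q)$ for all $f$.
\end{enumerate}
\end{thm}
Item (1) follows from the axioms of a partial quasi-state by a partition of unity, see \cite{EP1}. These axioms are established for arbitrary $\omega$ in \cite{FOOO2}. In item (2), the fiber over $q$ has nonzero Floer cohomology by \cite{FOOO1}, and so by \cite{FOOO2} it is heavy in the sense of \cite{EP2}.

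Applying $c\leq\ell^+$ to the flow of $-f$, we get
\begin{equation}\label{eqn:lower}
\ell^-_\infty(\phi_f)\geq\langle f\rangle-f(q)
\end{equation}
for every point $q$ as in item (2).

\section{Packings and the packing criterion}\label{sec:packings}
\subsection{The packing criterion}
Measures are finite Borel measures, and they are positive unless we call them signed. We write $\nu(f)=\int f\,d\nu$.

\begin{dfn}
A measure $\nu$ on $\Delta$ is \textit{invariant} if every reflection $R:U\to U$ preserves $\nu|_U$.
\end{dfn}

\begin{dfn}
Let $S\subset\Delta$. A \textit{packing} in $S$ is a finite family of compact sets $K_i\subset\Delta$ for which there are $\psi_i\in\Ham$ such that the sets $\psi_i(\mu^{-1}(K_i))$ are pairwise disjoint and lie in $\mu^{-1}(S)$. The sets $K_i$ themselves may overlap, and need not lie in $S$. The \textit{packing number} of a measure $\nu$ in $S$ is
\[
\pk_S(\nu)=\sup\sum_i\nu(K_i),
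\]
where the supremum runs over all packings in $S$. We write $\pk(\nu)=\pk_\Delta(\nu)$.
\end{dfn}
If $S_1,\ldots,S_n$ are disjoint, then packings in these sets can be combined. Hence
\begin{equation}\label{eqn:superadd}
\pk(\nu)\geq\sum_j\pk_{S_j}(\nu).
\end{equation}

\begin{thm}\label{thm:criterion}
Let $f\in C(\Delta)$ and $B\geq0$. Suppose that
\begin{enumerate}
\item $\nu(f)\geq0$ for every invariant measure $\nu$;
\item $\nu(f)\leq B$ for every invariant measure $\nu$ with $\pk(\nu)\leq1$.
\end{enumerate}
Then $[f]\leq B$.
\end{thm}
\begin{proof}
By the Hahn--Banach theorem there is a linear functional $\sigma$ on $C(\Delta)$ with $\sigma(f)=[f]$ and $|\sigma(g)|\leq[g]$ for all $g$. It is bounded, so it is a signed measure. By Lemma \ref{lem:reflection}, every reflection preserves the restriction of $\sigma$ to its domain. The Jordan decomposition $\sigma=\sigma_+-\sigma_-$ is unique, so $\sigma_+$ and $\sigma_-$ are invariant.

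Let $(K_i)$ be a packing, with diffeomorphisms $\psi_i$. Choose open neighborhoods $O_i$ of $K_i$ in $\Delta$ so that the sets $\psi_i(\mu^{-1}(O_i))$ are still disjoint. Let $0\leq u_i\leq1$ be smooth with compact support in $O_i$. Lemma \ref{lem:sikorav} gives
\[
\sum_i\sigma(u_i)\leq\Big[\sum_iu_i\Big]\leq1.
\]
The supremum of $\sigma(u_i)$ over all such $u_i$ is $\sigma_+(O_i)\geq\sigma_+(K_i)$. Hence $\pk(\sigma_+)\leq1$, and
\[
[f]=\sigma_+(f)-\sigma_-(f)\leq\sigma_+(f)\leq B.\qedhere
\]
\end{proof}

\subsection{Admissible functions}
\begin{dfn}
Let $D>0$. A bounded Borel function $G\geq0$ on $[0,D)$ is \textit{$D$-admissible} if every measure $\eta$ on $[0,D)$ satisfies
\[
\eta(G)\leq\sup\Big\{\sum_{i=1}^n\eta([0,a_i])\ \Big|\ n\geq1,\ a_i>0,\ \sum_{i=1}^n a_i<D\Big\}.
\]
\end{dfn}
The $D$-admissible functions form a convex set, which contains the constant $1$. The extension by zero of a $D$-admissible function is $D'$-admissible for all $D'>D$.

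The following lemma is the dual form of a classical fact in bin packing: items whose sizes have a decreasing density can be packed without waste, see \cite{CL}. We include a proof.

\begin{lem}\label{lem:binpacking}
Let $G\geq0$ be continuous and convex on $[0,D]$, with $G(D)=0$ and $\int_0^DG\leq D$. Then $G$ is $D$-admissible.
\end{lem}
\begin{proof}
We may assume that the supremum in the definition equals $1$. Put $F(a)=\eta([0,a))$ and $\Phi(a)=\int_0^aF$. Then $\sum F(a_i)\leq1$ whenever $\sum a_i\leq D$.

Fix $0<a<D$ and write $D=na+e$ with $n\geq1$ an integer and $0\leq e<a$. We have
\begin{align*}
nF(a)+F(t)+F(e-t)&\leq1\qquad\text{for }0<t<e,\\
(n-1)F(a)+F(t)+F(a+e-t)&\leq1\qquad\text{for }e<t<a.
\end{align*}
Integrating in $t$ and adding, we get $(D-a)F(a)+2\Phi(a)\leq a$. Equivalently, almost everywhere,
\[
\Big(\frac{\Phi(a)}{(D-a)^2}\Big)'\leq\frac{a}{(D-a)^3}=\Big(\frac{a^2}{2D(D-a)^2}\Big)'.
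\]
Therefore $\Phi(a)\leq a^2/(2D)$ for $0<a\leq D$.

The function $G_a(\rho)=\max(a-\rho,0)$ has $\eta(G_a)=\Phi(a)$ and $\int_0^DG_a=a^2/2$. So $\eta(G_a)\leq D^{-1}\int_0^DG_a$. By convexity, $G$ is an integral of the functions $G_a$ with positive weights. Hence $\eta(G)\leq D^{-1}\int_0^DG\leq1$.
\end{proof}

\subsection{Packings along probes}
Let $(w,\rho)$ be integral affine coordinates in which $\rho$ is the affine distance to an edge of $\Delta$. Following \cite{Mc2}, we call $\{w_0\}\times[0,D)$ a \textit{probe} of length $D$ if it starts in the interior of that edge and otherwise lies in $\operatorname{Int}\Delta$.

We use two elementary facts about a connected symplectic surface of finite area. Closed discs of smaller total area embed disjointly in it. Two closed embedded discs of equal area are related by a compactly supported Hamiltonian isotopy.

\begin{lem}\label{lem:probes}
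Let $S=\{(w,\rho)\mid w\in I,\ 0\leq\rho<D(w)\}$ be a union of probes, where $I$ is an open interval or a point and $D$ is continuous. Let $G$ be a bounded continuous function on $S$ such that $G(w,\cdot)$ is $D(w)$-admissible for all $w\in I$. Then $\int_SG\,d\nu\leq\pk_S(\nu)$ for every measure $\nu$.
\end{lem}
\begin{proof}
Let $J\subset I$ be a compact interval or a point, and let $\sum a_i<D'<\min_JD$. For a small open interval $J'\supset J$, the set $\mu^{-1}(J'\times[0,D'))$ is the product of the annulus $J'\times S^1$ with an open disc of area $D'$. Choose compactly supported Hamiltonian isotopies of this disc that move the round discs of areas $a_i$ to disjoint positions. Multiply their Hamiltonians by a function of $w$ that is supported in $J'$ and equals $1$ near $J$. This shows that the sets $J\times[0,a_i]$ form a packing in $J\times[0,D')$. The lemma follows when $I$ is a point.

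Let $I$ be an interval and $\varepsilon>0$. By inner regularity we may assume that $\nu$ has compact support in $S$. Choose finitely many disjoint short compact intervals $J\subset I$ that carry all but $\varepsilon$ of the mass of $w_*\nu$. Let $w_J$ be a minimum point of $D$ on $J$. If the intervals are short enough, then every point $(w,\rho)\in\operatorname{supp}\nu$ with $w\in J$ satisfies
\[
\rho<D(w_J),\qquad G(w,\rho)\leq G(w_J,\rho)+\varepsilon .
\]
Apply the admissibility of $G(w_J,\cdot)$ to the image under $\rho$ of $\nu|_{\{w\in J\}}$. The resulting packings for different $J$ lie in disjoint subsets of $S$. Summing over $J$ and letting $\varepsilon\to0$ completes the proof.
\end{proof}

\section{Invariant measures and their packing numbers}\label{sec:measures}
\subsection{Level polygons}
Let $d:\Delta\to\R$ be the least affine distance to an edge. In each example below we specify a number $d_*$. For $0\leq d<d_*$, the level set $C_d$ is the boundary of a polygon with the same normal fan as $\Delta$. We put
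\[
\Delta^\circ=\{d<d_*\},\qquad r=d_*-d.
\]
The vertices of the $C_d$ sweep out half-open segments, one for each vertex of $\Delta$. We call them the \textit{corner rays}. The other points of $\Delta^\circ$ are called \textit{regular}.

We parametrize $C_d$ by affine arc length $\xi$, starting from a vertex, and denote its total length by $|C_d|$. Let $\Lambda_d\subset\R$ be the group generated by its side lengths. The Lebesgue measure on $\Delta^\circ$ is the product of $d\xi$ with the length element in the variable $d$.

In each example we also list involutions of $\Delta$ that reverse all the chords in one direction. They are reflections in the sense of Definition \ref{dfn:reflection} outside finitely many \textit{critical} chords. Finally, we single out a corner ray $p$ and a probe $p'$ of length $d_*$, which are the two ends of one critical chord. Both are parametrized by $d$.

\begin{ex}\label{ex:trapezoid}
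Let $\Delta$ be the trapezoid of $M_\delta$, and $d_*=\min(\delta,(1-\delta)/2)$. The involutions are
\[
Z(x,y)=(y,x),\qquad
X(x,y)=\begin{cases}(1+\delta-x-2y,\ y)&\text{ if }y\leq\delta,\\ (1-x-y,\ y)&\text{ if }y\geq\delta.\end{cases}
\]
The only critical chord is $y=\delta$, for $X$. We take $p=\{(d,\delta)\}$ and $p'=X(p)$. Starting from $p$, the sides of $C_d$ have lengths $e,s,s+e,s$, where
\[
e=\delta-d,\qquad s=1-\delta-2d.
\]
On $C_d$ we have $Z(\xi)=e-\xi$ and $X(\xi)=2e+s-\xi$. The four corner rays are $p$, $Zp$, $XZp$ and $ZXZp$.
\end{ex}

\begin{ex}\label{ex:rectangle}
Let $\Delta=[0,\lambda]\times[0,1]$ with $\lambda>1$, and $d_*=1/2$. Let $X(x,y)=(\lambda-x,y)$ and $Y(x,y)=(x,1-y)$. Let $Z$ reverse the chords on which $x+y$ is constant. The critical chords are $x+y=1$ and $x+y=\lambda$, for $Z$, and they are exchanged by $XY$. We take $p=\{(d,1-d)\}$ and $p'=Z(p)$. The sides of $C_d$ have lengths $e=\lambda-2d$ and $s=1-2d$. With origin $(d,d)$, we have $Z(\xi)=-\xi$, $X(\xi)=e-\xi$ and $Y(\xi)=-s-\xi$.
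\end{ex}

\begin{ex}\label{ex:pentagon}
Let $\Delta=\{|x|\leq1,\ |y|\leq1,\ x+y\leq1\}$, and $d_*=1$. Let $X,Y,Z$ reverse the chords on which $y$, $x$, $x+y$ respectively are constant. In each direction the critical chord is the one through the origin. We take $p=\{(r,0)\}$ and $p'=X(p)=\{(-r,0)\}$. Starting from $(-r,-r)$, the sides of $C_d$ have lengths $2r,r,r,r,2r$. We have $Z(\xi)=-\xi$, $X(\xi)=2r-\xi$ and $Y(\xi)=-2r-\xi$.
\end{ex}

For the rest of this section, $\Delta$ is one of these three polygons.

\begin{lem}\label{lem:examples}
\leavevmode
\begin{enumerate}
\item The listed involutions preserve $d$. On $C_d$ they generate the group of all maps $\xi\mapsto\pm\xi+t$ with $t\in\Lambda_d$.
\item Every corner ray is obtained from $p$ by a chain of reflections, each applied to a corner ray in its domain.
\item A critical chord meets $\Delta^\circ$ in two segments. Each is a corner ray, or is obtained from $p'$ by a chain of reflections.
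\end{enumerate}
\end{lem}
\begin{proof}
On the domain of each of these reflections, $d$ is the least distance to the two edges that it exchanges and to the edges parallel to its chords. So $d$ is preserved. In the three examples, the generated group contains the translations by $e+s$, by $e$ and $s$, and by $2r$ respectively. Together with the lengths $|C_d|=2e+3s$, $2e+2s$ and $7r$, these numbers generate $\Lambda_d$. This proves (1).

For (2), use $Z,X,Z$ in the trapezoid, $X,Y,X$ in the rectangle and $Y,X,Y,X$ in the pentagon. In (3), the segments that are not corner rays are $p'$ itself, $XYp'$ in the rectangle and $Zp'$ in the pentagon.
\end{proof}

\subsection{The completion of an invariant measure}
An invariant measure need not be preserved by the involutions along their critical chords. We correct this by changing it on the corner rays.

\begin{dfn}
Let $\nu$ be an invariant measure. Its \textit{completion} $\tilde\nu$ is the following measure on $\Delta^\circ$. It equals $\nu$ on the regular points. On each corner ray it is a copy of $\nu|_{p'}$, transferred by the parameter $d$.
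\end{dfn}

We disintegrate $\tilde\nu$ along $d$ into probability measures $\nu_d$ on $C_d$. For an arc $[u,v]$ of $C_d$, the symbol $\int_u^v\varphi\,d\nu_d$ denotes the integral in which the two endpoints have weight $1/2$.

\begin{lem}\label{lem:arcs}
For $d_*\tilde\nu$-almost every $d$, the identity
\[
\int_u^v\varphi\,d\nu_d=\frac1{|C_d|}\int_u^v\varphi\,d\xi
\]
holds in each of the following cases:
\begin{enumerate}
\item $u,v\in\frac12\Lambda_d$ and $\varphi$ is constant on $[u,v]$;
\item $u,v\in\Lambda_d$ and $\varphi$ is affine on $[u,v]$.
\end{enumerate}
Here $d_*\tilde\nu$ is the image of $\tilde\nu$ under the function $d$. Moreover, $\nu_d$ is preserved by the listed involutions.
\end{lem}
\begin{proof}
Outside its critical chords, a listed involution is locally affine and preserves $d$. It therefore sends regular points to regular points and corner rays to corner rays, and it preserves $\tilde\nu$ there. On a critical chord it exchanges two segments, which carry the same measure by Lemma \ref{lem:examples}(3). Thus it preserves $\tilde\nu$, and hence almost every $\nu_d$. By Lemma \ref{lem:examples}(1), such a measure $\nu_d$ is invariant under $\xi\mapsto\pm\xi+t$ for all $t\in\Lambda_d$.

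Lift $\nu_d$ to a periodic measure on $\R$, and put $N(u)=\int_0^ud\nu_d$. The function $N$ is monotone, it is additive on $\Lambda_d$, and $N(|C_d|)=1$. So $N(u)=u/|C_d|$ on $\Lambda_d$. If $2u\in\Lambda_d$, then the symmetry about $u$ gives $N(2u)=2N(u)$. This proves (1). In case (2), the symmetry $\xi\mapsto u+v-\xi$ allows us to replace $\varphi$ by its value at the midpoint.
\end{proof}

In particular, for an affine function $f$ on $\Delta$, the number $\nu_d(f)$ is the mean of $f$ over $C_d$.

The next lemma shows that the mass added on the corner rays is available for packing. For the trapezoid with $\delta<1/3$, we prolong the two corner rays that start on the edge $x+y=1$ up to the point $(1/3,1/3)$, which is excluded. We say that these prolonged rays have length $1/3$. All other corner rays have length $d_*$.

\begin{lem}\label{lem:corner}
Let $Q$ be a corner ray, prolonged as above, and let $D$ be its length. If $G$ is $D$-admissible, then $\int_QG\,d\tilde\nu\leq\pk_Q(\nu)$.
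\end{lem}
\begin{proof}
Let $p'_a=p'\cap\{d\leq a\}$. It suffices to show that the sets $p'_{a_i}$ form a packing in $Q$ whenever $a_i<d_*$ and $\sum a_i<D$.

Near the vertex $v$ of $Q$, the manifold is $\C^2$ with its standard action, and $\mu^{-1}(Q)$ is given by $|z_1|=|z_2|$. The circle generated by $\pi|z_1|^2-\pi|z_2|^2$ acts freely on $\mu^{-1}(Q\setminus v)$. The quotient $A_Q$ is an open annulus whose area is the length of $Q$. A compactly supported Hamiltonian isotopy of such a reduced surface is covered by a Hamiltonian isotopy of $M$. To obtain it, pull the Hamiltonian back to the hypersurface and extend it to $M$.

For the ray $p$, we perform the reduction over the whole critical chord with the vertex removed. The result is an open disc that contains $A_p$. The set $\mu^{-1}(p'_a)$ is the preimage of a closed disc of area $a$ in it. If $a<d_*$, we can move this disc into $A_p$.

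Next we apply the diffeomorphisms of Lemma \ref{lem:reflection} along a chain as in Lemma \ref{lem:examples}(2). They carry the hypersurface over one corner ray to the hypersurface over the next, near any given compact part, and induce area preserving maps of the quotients. Thus $\mu^{-1}(p'_a)$ is Hamiltonian isotopic to the preimage of a closed disc of area $a$ in $A_Q$. It is then Hamiltonian isotopic to the preimage of any such disc. It remains to choose disjoint discs of areas $a_i$ in $A_Q$.
\end{proof}

\subsection{A lower bound for the packing number}
Fix an edge of $\Delta$. The corresponding sides of the $C_d$ sweep out a region
\[
\{0\leq\rho<d_*,\ 0\leq w\leq L+kr\},\qquad \rho=d,
\]
in integral affine coordinates in which $w=0$ is either one of its two corner rays. The values of $(L,k)$ are as follows.
\begin{center}
\begin{tabular}{l|l}
polygon&$(L,k)$ for the edges, in cyclic order\\ \hline
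trapezoid, $\delta\geq1/3$&$(\frac{3\delta-1}2,1),\ (0,2),\ (\frac{3\delta-1}2,3),\ (0,2)$\\
trapezoid, $\delta<1/3$&$(0,1),\ (1-3\delta,2),\ (1-3\delta,3),\ (1-3\delta,2)$\\
rectangle&$(\lambda-1,2),\ (0,2),\ (\lambda-1,2),\ (0,2)$\\
pentagon&$(0,2),\ (0,1),\ (0,1),\ (0,1),\ (0,2)$
\end{tabular}
\end{center}
We divide each region into a \textit{strip} $0<w<L$, which may be empty, and $k$ \textit{triangles} $L+(j-1)r<w<L+jr$. The segments that separate these pieces are called \textit{walls}. A wall is a corner ray or a probe of length $d_*$.

For the trapezoid with $\delta<1/3$, the complement of $\Delta^\circ$ is a triangle of positive area, and we add it to the strips. For each of the three edges with $L>0$, we choose $w=0$ to be a corner ray that starts on the edge $x+y=1$. We then prolong the strip to
\[
0<w<1-3\delta,\qquad 0\leq\rho<D(w):=(1-w)/3.
\]
Inside $\Delta\setminus\Delta^\circ$, the three prolonged strips are the cones from $(1/3,1/3)$ over its three open sides. They are disjoint from each other and from the prolonged corner rays.

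\begin{dfn}\label{dfn:G}
We define a function $G\geq0$ on $\Delta$, which vanishes outside $\Delta^\circ$.
\begin{enumerate}
\item On the triangles, $G=\dfrac{3r}{2d_*}$.
\item On the strips that are not prolonged, $G=\dfrac{3r^2}{d_*^2}$.
\item On the prolonged strips, $G=D(w)\Big(\theta\,\dfrac{2r}{\delta^2}+(1-\theta)\dfrac{3r^2}{\delta^3}\Big)$ for $\rho<\delta$, where $\theta=\dfrac{1+\delta}{1+3\delta}$.
\item On a wall, $G$ is the average of its limits from the two sides.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:capacity}
For every invariant measure $\nu$ we have $\tilde\nu(G)\leq\pk(\nu)$. For almost every $d$, the number $\nu_d(G)$ is the mean of $G$ over $C_d$.
\end{prop}
\begin{proof}
By \eqref{eqn:superadd}, for the first claim it suffices to prove $\int_SG\,d\tilde\nu\leq\pk_S(\nu)$ when $S$ is a strip, a triangle or a wall. Recall that $\tilde\nu\leq\nu$ outside the corner rays.

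A strip is a union of probes. On a probe of length $D$ in the strip, $G$ is convex, vanishes at $D$ and has integral $D$. So Lemmas \ref{lem:binpacking} and \ref{lem:probes} apply.

A triangle is a union of probes in two ways, one parallel to each of its walls. On a probe of length $D\leq d_*$, consider the function
\[
G_D(\rho)=\Big(1-\frac D{d_*}\Big)\cdot1+\frac D{d_*}\cdot2\Big(1-\frac\rho D\Big)=1+\frac{D-2\rho}{d_*}.
\]
It is $D$-admissible, because it is a convex combination of two $D$-admissible functions. Hence Lemma \ref{lem:probes} applies to each of the two families. The two probes through a point at level $\rho$ have lengths that satisfy $D_1+D_2=d_*+\rho$. Therefore
\[
\tfrac12\big(G_{D_1}(\rho)+G_{D_2}(\rho)\big)=\tfrac32\Big(1-\frac\rho{d_*}\Big)=G.
\]
Averaging the two inequalities gives the claim for the triangle.

On a wall of length $D$, both one-sided limits of $G$ are $D$-admissible by Lemma \ref{lem:binpacking}. Here we use that the side $w=0$ of a prolonged strip is a corner ray of length $D(0)=1/3$, and that $D(1-3\delta)=\delta$. So $G$ is $D$-admissible on the wall. We apply Lemma \ref{lem:probes} if the wall is a probe, and Lemma \ref{lem:corner} if it is a corner ray.

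For the second claim, note that the walls meet $C_d$ at distances from its vertices that are integer multiples of $r$. For the trapezoid with $\delta<1/3$ we have $r=e\in\Lambda_d$, and $G$ is affine between consecutive walls. In the other cases $2r\in\Lambda_d$, and $G$ is constant between consecutive walls. Lemma \ref{lem:arcs} and Definition \ref{dfn:G}(4) give the result.
\end{proof}

We record the integrals of $G$ over the level polygons. When no strip is prolonged, $\Delta$ has area $d_*\sum L+\frac12d_*^2\sum k$, where the sums run over the edges. So
\begin{equation}\label{eqn:massG}
\int_{C_d}G\,d\xi=\frac{3r^2}{d_*^2}\sum L+\frac{3r^2}{2d_*}\sum k=\frac{3\operatorname{Area}(\Delta)}{d_*^3}\,r^2 .
\end{equation}
For the trapezoid with $\delta<1/3$ there are eight triangles and three strips. The mean of $D(w)$ over $0<w<1-3\delta$ is $(1+3\delta)/6$. So
\begin{equation}\label{eqn:massGsmall}
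\int_{C_d}G\,d\xi=\frac{12r^2}\delta+(1-3\delta)\frac{(1+\delta)r+3r^2}{\delta^2}
=\frac{1+\delta}{\delta^2}\big((1-3\delta)r+3r^2\big).
\end{equation}

\section{Proof of the main theorems}\label{sec:proofs}
The following statement gives the upper bound whenever no strip is prolonged.

\begin{prop}\label{prop:upper}
Let $\Delta$ be the trapezoid with $\delta\geq1/3$, the rectangle or the pentagon. Let $f\in C(\Delta)$ satisfy the following conditions.
\begin{enumerate}
\item The function $f$ vanishes on $\Delta\setminus\Delta^\circ$, and its values at the vertices of each $C_d$ sum to zero.
\item There is $\kappa\geq0$ such that $\int_{C_d}f\,d\xi=\kappa r^2$ for all $d<d_*$.
\item For every invariant measure $\nu$ and almost every $d$, the number $\nu_d(f)$ is the mean of $f$ over $C_d$.
\end{enumerate}
Then $[f]\leq\langle f\rangle$. Condition (3) holds automatically if $f$ is affine.
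\end{prop}
\begin{proof}
Integrating (2), we find $\langle f\rangle=\kappa d_*^3/(3\operatorname{Area}(\Delta))$. By \eqref{eqn:massG}, the functions $f$ and $\langle f\rangle G$ have the same integral over each $C_d$.

Let $\nu$ be invariant. By Lemma \ref{lem:examples}(2), it induces the same measure on all corner rays, and the same is true of $\tilde\nu$. So condition (1) gives $\nu(f)=\tilde\nu(f)$. Condition (3) and Proposition \ref{prop:capacity} then give
\[
\nu(f)=\langle f\rangle\,\tilde\nu(G),\qquad 0\leq\tilde\nu(G)\leq\pk(\nu).
\]
We conclude by Theorem \ref{thm:criterion}. The last sentence of the statement follows from Lemma \ref{lem:arcs}.
\end{proof}

We begin with $M_\delta$. The circle actions with Hamiltonians $x$ and $y$ are conjugate by Lemma \ref{lem:reflection}. Hence $h=x+y$ generates $\alpha^2$. Its mean is
\[
m=\langle h\rangle=\frac{2(1+\delta+\delta^2)}{3(1+\delta)}.
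\]
Put $h_0=(1+\delta)/2$ and $A=\min(2\delta,h_0)$. The value claimed in Theorem \ref{thm:blowup} is $(m-A)/2$.

The potential of $M_\delta$ is
\[
z_1+z_2+T^{-\delta}z_1z_2+Tz_1^{-1}z_2^{-1}.
\]
A point with $z_1=z_2=z$ is critical if $T^{-\delta}z^4+z^3-T=0$. By the Newton polygon, this equation has a root of valuation $\delta$ if $\delta\leq1/3$, and a root of valuation $(1+\delta)/4$ if $\delta\geq1/3$. So \eqref{eqn:lower} gives $\ell^-_\infty(\alpha^2)\geq m-A$. In view of \eqref{eqn:sum}, Theorem \ref{thm:blowup} is reduced to the inequality
\begin{equation}\label{eqn:goal}
[h]\leq m-A.
\end{equation}

On $C_d$, the function $h-h_0$ equals $-s/2$ on the side of length $e$ and $s/2$ on the side of length $s+e$. It has mean zero on the other two sides. Thus its values at the four vertices sum to zero, and
\begin{equation}\label{eqn:massh}
\int_{C_d}(h-h_0)\,d\xi=s^2/2 .
\end{equation}

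\subsection{Case one: the blow-up with $\delta\geq1/3$}\label{sec:large}
Here $A=h_0$ and $s=2r$. The set $\Delta\setminus\Delta^\circ$ lies on the line $h=h_0$. By \eqref{eqn:massh}, Proposition \ref{prop:upper} applies to $f=h-h_0$ with $\kappa=2$. This proves \eqref{eqn:goal}.\qed

\subsection{Case two: the blow-up with $\delta<1/3$}\label{sec:small}
Here $A=2\delta$. Put $L=1-3\delta$, so that
\[
s=L+2r,\qquad |C_d|=3L+8r,\qquad h_0-A=\frac L2,\qquad \frac23-A=\frac{2L}3.
\]
The triangle $\Delta\setminus\Delta^\circ$ has vertices
\[
P_0=(\delta,\delta),\qquad P_1=(1-2\delta,\delta),\qquad P_2=(\delta,1-2\delta).
\]
The closures of $p$ and $p'$ are $\bar p=p\cup\{P_0\}$ and $\bar p'=p'\cup\{P_1\}$. For a measure $\nu$, put
\[
N(\nu)=\nu(\Delta\setminus\bar p)+\nu(\bar p').
\]

\begin{lem}\label{lem:N}
We have $N(\nu)\leq\pk(\nu)$.
\end{lem}
\begin{proof}
Let $K\subset\Delta\setminus\bar p$ be compact. For small $\varepsilon>0$, it misses the segment $(0,\delta+\varepsilon)\times\{\delta\}$. Consider the reduced surface over the chord $y=\delta$, as in the proof of Lemma \ref{lem:corner}. This segment gives an annulus of area $\delta+\varepsilon$ in it, and $\bar p'$ gives a closed disc of area $\delta$. We move the disc into the annulus and leave $\mu^{-1}(K)$ in place. Thus $K$ and $\bar p'$ form a packing. Now take the supremum over $K$.
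\end{proof}

\begin{lem}\label{lem:identity}
Every invariant measure $\nu$ satisfies
\[
\nu(h-A)=\Big(m-\frac23\Big)\tilde\nu(G)+\frac{2L}3N(\nu).
\]
\end{lem}
\begin{proof}
We compute the contributions of four subsets of $\Delta$ to $\nu(h-A)$.
\begin{enumerate}
\item \textit{The regular points.} By \eqref{eqn:massh} and \eqref{eqn:massGsmall},
\[
\int_{C_d}\Big(h-\frac23\Big)d\xi=\frac{(L+2r)^2}2-\frac L6(3L+8r)=\frac23(Lr+3r^2)=\Big(m-\frac23\Big)\int_{C_d}G\,d\xi,
\]
since $m-\frac23=\frac{2\delta^2}{3(1+\delta)}$. Lemma \ref{lem:arcs} and Proposition \ref{prop:capacity} give $\tilde\nu(h-\frac23)=(m-\frac23)\tilde\nu(G)$.

Let $n$ be the $\nu$-mass of the regular points. The measure $\tilde\nu$ has total mass $n+4\nu(p')$, and the corner rays contribute $4\nu(p')\cdot L/2$ to $\tilde\nu(h-A)$. Hence the regular points contribute
\[
\Big(m-\frac23\Big)\tilde\nu(G)+\frac{2L}3\big(n+4\nu(p')\big)-2L\nu(p')
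=\Big(m-\frac23\Big)\tilde\nu(G)+\frac{2L}3\big(n+\nu(p')\big).
\]

\item \textit{The corner rays.} They carry equal measures, so they contribute
\[
4\nu(p)\cdot\frac L2=\frac{2L}3\cdot3\nu(p).
\]
The number $3\nu(p)$ is the mass of the corner rays other than $p$.

\item \textit{The triangle $\Delta\setminus\Delta^\circ$ without its vertices.} Use the coordinates
\[
(y_1,y_2,y_3)=(x-\delta,\ y-\delta,\ 1-\delta-x-y).
\]
The reflection $Z$ exchanges $y_1$ and $y_2$. The involution $X$ exchanges $y_1$ and $y_3$, and is a reflection where $y_2>0$. On the open side $y_2=0$ it agrees with $ZXZXZ$, and in this composition $X$ is applied only at points with $y_2>0$. So on this subset $\nu$ is invariant under all permutations of the $y_i$. The contribution is therefore $\frac23-A=\frac{2L}3$ times its mass.

\item \textit{The three vertices.} The function $h-A$ vanishes at $P_0$ and equals $L$ at $P_1$ and $P_2$. Since $Z$ exchanges $P_1$ and $P_2$, the contribution is
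\[
2L\nu(P_1)=\frac{2L}3\big(\nu(P_1)+\nu(P_2)+\nu(P_1)\big).
\]
\end{enumerate}
The sum of the four contributions is the stated expression.
\end{proof}

Both coefficients in Lemma \ref{lem:identity} are positive, and their sum is $m-A$. By Proposition \ref{prop:capacity} and Lemma \ref{lem:N}, every invariant measure satisfies
\[
0\leq\nu(h-A)\leq(m-A)\pk(\nu).
\]
Theorem \ref{thm:criterion} gives \eqref{eqn:goal}. The proof of Theorem \ref{thm:blowup} is complete.\qed

\subsection{Case three: the product of two spheres}\label{sec:product}
We work with the rectangle of Example \ref{ex:rectangle}, and put $m=1/(6\lambda)$. Its toric loops have finite order. We therefore construct a loop $\gamma$ from a nonlinear function on the rectangle, compute its norms, and then compare it with $\beta$.

Choose $1<t_0<t_1<\lambda$, and a smooth function $\chi$ that equals $1$ on $(-\infty,t_0]$ and $0$ on $[t_1,\infty)$. Put
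\[
u=\big(\tfrac12-y\big)\chi(x+y),\qquad f=2u .
\]
Outside $K=\Delta\cap\{t_0\leq x+y\leq t_1\}$, the function $u$ is locally integral affine. So its time-one map is the identity outside $\mu^{-1}(K)$. Near $K$ we have $u\circ Z=-u$.

Let $\psi\in\tHam$ be a lift of the diffeomorphism that Lemma \ref{lem:reflection} provides for $Z$ and $K$. It conjugates the time-one map of $u$ to its inverse. Hence
\[
\gamma=\psi\phi_u\psi^{-1}\phi_u
\]
lies in $\pi_1(\Ham)$. Since $\gamma$ is central, we have $\gamma^k=\psi\phi_u^k\psi^{-1}\phi_u^k$ for all $k\in\Z$. By \eqref{eqn:conj}, the distance between $\gamma^k$ and $\phi_f^k$ is bounded. In particular, $\|\gamma\|_\infty=[f]$ and $\bar c(\gamma^{\pm1})=\bar c(\phi_{\pm f})$.

We check the conditions of Proposition \ref{prop:upper}. The function $f$ vanishes on the line $y=1/2$, which contains $\Delta\setminus\Delta^\circ$. Its values at the vertices of $C_d$ are $s,-s,0,0$. We divide $C_d$ into the following arcs, all with endpoints in $\Lambda_d$.
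\begin{enumerate}
\item On the left side, $f$ is affine with mean zero.
\item On the part of the bottom side where $x+y\leq1$, which has length $s$, we have $f=s$.
\item The two arcs where $1\leq x+y\leq\lambda$ are exchanged by $Z$, and $f\circ Z=-f$ on them.
\item On the remaining arc, $f=0$.
\end{enumerate}
Thus $\int_{C_d}f\,d\xi=s^2=4r^2$, and Lemma \ref{lem:arcs} gives $\nu_d(f)=s^2/|C_d|$. It follows that $\langle f\rangle=m$ and $\|\gamma\|_\infty\leq m$.

The fibers with $y\neq1/2$ are displaceable. By Theorem \ref{thm:floer}(1) we have $\zeta(\pm f)=0$, that is, $\bar c(\gamma^{\pm1})=\mp m$. Hence $\ell^-_\infty(\gamma)\geq m$, and \eqref{eqn:sum} gives
\[
\ell^+_\infty(\gamma)=0,\qquad\|\gamma\|_\infty=\ell^-_\infty(\gamma)=m.
\]

Finally, consider the polygon \eqref{eqn:F2}. The map $(x,y)\mapsto(-x,y)$ is a reflection of the whole polygon, and $(x,y)\mapsto(x,1-y)$ is a reflection on $|x|<(\lambda-1)/2$. By Lemma \ref{lem:reflection}, every fiber except the one over $(0,1/2)$ is displaceable. The function $y-1/2$ has mean
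\[
\frac1\lambda\int_0^1\big(y-\tfrac12\big)(\lambda-1+2y)\,dy=m.
\]
So Theorem \ref{thm:floer}(1) gives $\bar c(\beta^{\pm1})=\mp m$.

We now have $\bar c(\beta^k)=\bar c(\gamma^k)=-km$ for all $k\in\Z$, so both classes have infinite order. Since $\pi_1(\Ham)$ has rank one, there are nonzero integers $j,k$ with $\beta^j=\gamma^k$. Applying $\bar c$ gives $j=k$. Thus $\beta$ and $\gamma$ have the same asymptotic norms, which proves Theorem \ref{thm:product}.\qed

\subsection{Case four: the monotone blow-ups at two and three points}\label{sec:monotone}
For two points, $\Delta$ is the pentagon of Example \ref{ex:pentagon}. Replacing $f$ by $-f$ if necessary, we assume that $\langle f\rangle=f(b)\geq0$. The set $\Delta\setminus\Delta^\circ$ is the origin. The five vertices of $\Delta$ sum to zero, and $C_d=r\,\partial\Delta$. So Proposition \ref{prop:upper} applies and gives $\|\gamma\|_\infty\leq f(b)$.

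The potential is $T\sum_iz^{v_i}$. The Laurent polynomial $\sum_iz^{v_i}$ attains a minimum on $\R_{>0}^2$, which gives a critical point of valuation zero. By \eqref{eqn:lower}, we get $\|\gamma\|_\infty\geq f(b)$.

For three points, $\Delta$ is the hexagon
\[
\{x+y+z=0,\ |x|,|y|,|z|\leq1\}.
\]
The transposition of two coordinates is a reflection on each of the two regions where the third coordinate is nonzero. For $a\neq0$, the points $(a,-a,0)$ and $(-a,a,0)$ are joined by the following chain of such reflections:
\[
(a,-a,0)\mapsto(0,-a,a)\mapsto(-a,0,a)\mapsto(-a,a,0).
\]
The same holds on the lines $x=0$ and $y=0$. Hence every invariant measure $\nu$ is invariant under all permutations of the coordinates, and $\nu(f)=0$ for every linear function $f$. Theorem \ref{thm:criterion} with $B=0$ gives $\|\gamma\|_\infty=0=|f(b)|$. The proof of Theorem \ref{thm:monotone} is complete.\qed

\begin{thebibliography}{99}
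\bibitem{ABM} M. Abreu, M. S. Borman and D. McDuff, Displacing Lagrangian toric fibers by extended probes, Algebr. Geom. Topol., \textbf{14} (2014), 687--752.

\bibitem{AM} M. Abreu and D. McDuff, Topology of symplectomorphism groups of rational ruled surfaces, J. Amer. Math. Soc., \textbf{13} (2000), 971--1009.

\bibitem{Br} J. Brendel, Hamiltonian classification of toric fibres and symmetric probes, arXiv preprint (2023).

\bibitem{BK} J. Brendel and J. Kim, Lagrangian split tori in $S^2\times S^2$ and billiards, arXiv preprint (2025).

\bibitem{CL} E. G. Coffman, Jr. and G. S. Lueker, Probabilistic Analysis of Packing and Partitioning Algorithms, Wiley, 1991.

\bibitem{EP1} M. Entov and L. Polterovich, Quasi-states and symplectic intersections, Comment. Math. Helv., \textbf{81} (2006), 75--99.

\bibitem{EP2} M. Entov and L. Polterovich, Rigid subsets of symplectic manifolds, Compos. Math., \textbf{145} (2009), 773--826.

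\bibitem{Ev} J. D. Evans, Symplectic mapping class groups of some Stein and rational surfaces, J. Symplectic Geom., \textbf{9} (2011), 45--82.

\bibitem{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Lagrangian Floer theory on compact toric manifolds I, Duke Math. J., \textbf{151} (2010), 23--174.

\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory, Mem. Amer. Math. Soc., \textbf{260} (2019), no. 1254.

\bibitem{HJL} V. Humili\`ere, A. Jannaud and R. Leclercq, Essential loops in completions of Hamiltonian groups, arXiv:2311.12164.

\bibitem{KL} Y. Karshon and E. Lerman, Non-compact symplectic toric manifolds, SIGMA, \textbf{11} (2015), 055.

\bibitem{Mc1} D. McDuff, Geometric variants of the Hofer norm, J. Symplectic Geom., \textbf{1} (2002), 197--252.

\bibitem{Mc2} D. McDuff, Displacing Lagrangian toric fibers via probes, Proc. Sympos. Pure Math., \textbf{82} (2011), 131--160.

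\bibitem{Os} Y. Ostrover, Calabi quasi-morphisms for some non-monotone symplectic manifolds, Algebr. Geom. Topol., \textbf{6} (2006), 405--434.

\bibitem{P1} L. Polterovich, Hamiltonian loops and Arnold's principle, Amer. Math. Soc. Transl. Ser. 2, \textbf{180} (1997), 181--187.

\bibitem{P2} L. Polterovich, Hamiltonian loops from the ergodic point of view, J. Eur. Math. Soc., \textbf{1} (1999), 87--107.

\bibitem{P3} L. Polterovich, The Geometry of the Group of Symplectic Diffeomorphisms, Birkh\"auser, 2001.

\bibitem{PS} L. Polterovich and E. Shelukhin, Lagrangian configurations and Hamiltonian maps, Compos. Math., \textbf{159} (2023), 2483--2520.
\end{thebibliography}

\end{document}
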